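\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\ft}{\mathsf t}
\newcommand{\mm}{\mathbf m}
\allowdisplaybreaks[2]
\title[Polynomial growth for cubic NLS]{Polynomial growth of Sobolev norms
for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For each $1<s<3$ we find $\alpha>0$ and arbitrarily small data in
$H^s(\T^2)$ for which the solution of the defocusing cubic nonlinear
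Schr\"odinger equation satisfies $\|u(t)\|_{H^{s-\alpha}}\to\infty$ and
$\limsup t^{-\alpha}\|u(t)\|_{H^{s-\alpha}}=\infty$. Thus the
subpolynomial bound conjectured by Bourgain fails in these spaces.
We tune a one-dimensional solution so that its harmonics switch
prescribed three-wave interactions on and off. They carry energy
through $d$ generations, with frequencies, times and stability
constants that are only exponential in $d$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T^2=(\R/2\pi\Z)^2$, with normalized measure, and consider
\begin{equation}\label{eq:nls}
 i\partial_tu=-\Delta u+|u|^2u,\qquad u(0)=u_0 .
\end{equation}
The equation is globally well posed in $H^s$ for $s>1$. Conservation of
the mass $M(u)=\int|u|^2$ and of the energy controls the $H^1$ norm. We
ask how fast the higher norms of one solution can grow. A function of
$x$ alone, or a frequency $(n,0)$, is called \emph{axial}.

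\begin{theorem}\label{thm:main}
For every $1<s<3$ there is $\alpha>0$ with the following property.
Every $H^s$ neighborhood of zero, or of any plane wave, contains a datum
whose solution satisfies
\[
 \lim_{t\to+\infty}\|u(t)\|_{H^{s-\alpha}}=\infty,\qquad
 \limsup_{t\to+\infty}\,t^{-\alpha}\|u(t)\|_{H^{s-\alpha}}=\infty .
\]
\end{theorem}

Both limits come from single Fourier coefficients, which are created in
polynomial time and then stay large.

\begin{theorem}\label{thm:modes}
For every $1<s<3$ there is $\alpha>0$ with the following property.
Every $H^s$ neighborhood of a sufficiently small constant contains a
datum such that, for some $R_j\to\infty$ and axial frequencies $k_j$,
\[
 |k_j|^{s-\alpha}|\widehat u(k_j,t)|\ge\tfrac12R_j^{4\alpha}
 \qquad\text{for all }t\ge R_j^3 .
\]
\end{theorem}

Polynomial upper bounds for \eqref{eq:nls} go back to Bourgain
\cite{B96} and Staffilani \cite{St}. In \cite[\S5]{B00} Bourgain asked
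whether unbounded orbits exist, and conjectured that
$\|u(t)\|_{H^s}=O(t^\varepsilon)$ for every $\varepsilon>0$.
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained any
prescribed finite amplification, and Guardia and Kaloshin \cite{GuK}
reached it in polynomial time. There the datum depends on the
amplification. Unbounded orbits were found by Hani \cite{Ha} for
modified nonlinearities, and by Hani, Pausader, Tzvetkov and Visciglia
\cite{HPTV} on $\R\times\T^2$.

The closest work is that of Chen \cite{C}, who answered Bourgain's
question. For every $s>1$ he constructed small $H^s$ data with
$\|u(t)\|_{H^s}\to\infty$. For $s>2$ he also obtained
$\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$, which to our
knowledge is the fastest growth previously known. For $1<s<3$,
Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{C} and improves it
in two ways. The growth reaches a power of $t$, so Bourgain's
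conjecture is false for these data. It also takes place in a norm
strictly weaker than that of the datum. The power is obtained along a
sequence of times, whereas Chen's rate holds at all large times. We do
not treat $s\ge3$ or smooth data, and our $\alpha$ is small.

The general plan is Chen's. One inserts a high-frequency packet at a
finite-gap axial solution, lets it converge to a larger axial solution,
and repeats. We also take from \cite{C} the idea of assigning one
harmonic to each resonant triangle, the formula for the second-order
frequency shift, and a congruence modulo five. The auxiliary results
quoted from that paper are stated in
Sections~\ref{sec:chart}, \ref{sec:taylor} and~\ref{sec:limit}.
Resonances are activated one after another, by an external potential in
a linear equation, in the work of Chabert \cite{Ch}. Our topological
choice of terminal data is in the spirit of \cite{CMM}.

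\subsection{Strategy of the proof}

A harmonic $e^{i\beta x-i\nu t}$ of an axial solution couples three
waves when
\[
 k+k'-k''=(\beta,0),\qquad |k|^2+|k'|^2-|k''|^2=\nu .
\]
A cascade through $d$ generations gains $e^{cd}$ in $H^s$. In
\cite[\S7]{C} the lattice denominators and the stability constants cost
$e^{Cd^2\log d}$, and this fixes the rate. Three ingredients reduce the
cost to $e^{Cd}$.

First, we prescribe the relevant harmonics of the axial solution as
\emph{functions of slow time}, with an error smaller than any fixed
power of their size (Section~\ref{sec:axial}). The solution then acts
as a control, although the equation is autonomous.

Second, each generation is a square, obtained from the preceding one by
multiplication by $1+i$. This needs no denominators, but it creates
many unwanted right angles. We displace each vertex $p$ horizontally by
a multiple of $(|p|^2+Hp_y)/p_x$. Then $(\beta,\nu)$ determines the
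triangle, so each triangle can be addressed separately
(Section~\ref{sec:chain}).

Third, the transfer consists of $O(d)$ pulses, each with a bounded
effect on the linearized flow. They move energy up the chain and leave
part of it on the axis. They then empty the generations in reverse
order. Only four pairs of off-axis waves remain, and these decay
exponentially. Section~\ref{sec:insertion} turns this orbit into an
exact solution, and Section~\ref{sec:limit} iterates.

\smallskip
\noindent\emph{Conventions.}
Multiplying by $e^{2iM(u)t}$, we work with
\begin{equation}\label{eq:wick}
 i\partial_tu=-\Delta u+(|u|^2-2M(u))u .
\end{equation}
Fix $1<s<3$ and put
\[
 m=\lceil s\rceil,\qquad \kappa=\tfrac1{10}\min(s-m+1,3-s),\qquad
 s_0=s-\kappa .
\]
The large parameter is $K\in5\mathbb N$, and $R$ is an integer in
$[K^J,2K^J]$. The integer $J$ depends only on $s$ and is chosen last.
We write $X\preceq Y$ if $X\le CK^{C'}Y$, where \emph{$C'$ depends only
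on $s$}. The factor $C$, and the symbols $O$, $o$, $\lesssim$ as
$K\to\infty$, may also depend on $J$ and on the axial solution being
perturbed. For large $J$, any fixed negative power of $R$ absorbs the
finitely many powers of $K$ hidden in $\preceq$. Functions are
identified with their Fourier coefficients.

\section{An axial solution with prescribed harmonics}\label{sec:axial}

\subsection{Birkhoff coordinates}\label{sec:chart}

We use the following facts about \eqref{eq:wick} on the circle.
\begin{enumerate}
\item[(B1)] There is a canonical real analytic diffeomorphism
$z=\Phi(v)$ from $L^2$ to $\ell^2$, with inverse $\Psi$, $\Phi(0)=0$
and $D\Phi(0)=1$. The actions $I_n=|z_n|^2$ have sum $M$, and
$i\dot z_n=\omega_n(I)z_n$. Translation by $x_0$ and multiplication by
$e^{i\phi}$ multiply $z_n$ by $e^{inx_0}$ and $e^{i\phi}$. For every
$j\ge2$ the NLS hierarchy contains a flow
$iv_t=(-i\partial_x)^jv+N_j(v)$ whose Hamiltonian depends only on $I$.
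A monomial of degree $g\ge3$ in $N_j$ carries $j+1-g$ derivatives. See
\cite{GK,GKs}, and \cite[(2.2), \S7.5]{C} for this normalization.
\item[(B2)] For integers $j\ge1$, the maps $\Phi-1$ and $\Psi-1$ are
real analytic from $H^j$ to $H^{j+1}$ \cite{KST}.
\item[(B3)] The map $I\mapsto\chi(I)=(\omega_n(I)-n^2)_n$ is analytic
from a ball about zero in $\ell^2$ to $\ell^2$. One has $\chi(0)=0$ and
$D\chi(0)=-1$, and $D\chi(I)+1$ is compact. See
\cite[Theorem~18.1, Corollary~18.2]{Mo} and \cite[Appendix~A]{C}.
\item[(B4)] For fixed finitely supported $I$, one has
$\chi_n=\sum_{j=2}^6c_jn^{-j}+O(|n|^{-7})$ as $|n|\to\infty$, with
$c_2=c(I)$ as defined below \cite[(6.1)]{C}.
\end{enumerate}
Since $D\Phi$ is symplectic, its adjoint is conjugate to $D\Psi$ by
multiplication by $i$. Hence (B2), duality and interpolation give,
uniformly on a small $H^{m-1}$ ball,
\begin{equation}\label{eq:smooth}
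 D\Phi-1,\ D\Psi-1:\ H^j\to H^{j+1}\qquad(-2\le j\le m-1).
\end{equation}

Let $\mathsf H(I)=\int(|v_x|^2+\frac12|v|^4)-M^2$ be the Hamiltonian,
and put
\[
 c(I)=\sum I_n\omega_n-\mathsf H,\qquad A=M^2+2c,\qquad B=M^2+c .
\]
Then $dc=\sum I_n\,d\chi_n$. Thus $A,B$ are Lipschitz in $\ell^1$, and
$c(I)<0$ for small $I\ne0$. The form
$\operatorname{Im}\sum\bar z_ndz_n-\operatorname{Im}\int\bar v\,dv$ is
closed, so it has an analytic primitive $\mathcal G$ near zero in
$\ell^2$. Evaluation along the flow gives, as in \cite[Lemma~2.3]{C},
\begin{equation}\label{eq:liouville}
 \int|v|^4=2B+2\frac{d}{dt}\mathcal G .
\end{equation}

Let $\OO=\{a/(2b):a,b\text{ odd}\}$. This set is dense and contains no
integer. An integer combination of its elements with odd coefficient
sum lies in $\OO$. Fix a sufficiently small open $H^{m-1}$ ball of
sequences, on which in particular $\|D\chi+1\|\le1/4$. A nonzero axial
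solution is \emph{admissible} if its coordinates lie in this ball and
have finite support $F\subset5\Z$, and if $\chi_n\in\OO$ for $n\in F$.
Such a solution is smooth and periodic in time.

\subsection{Taylor coefficients of the chart}\label{sec:taylor}

Let $S=(y_a,e_a)$ be a set of distinct integers with signs $e_a=\pm1$
and charge $\sum e_a=1$. Denote by $\mathcal C(S)$ the Taylor
coefficient of $\Psi$ at zero of the monomial
$\prod_{e_a=1}z_{y_a}\prod_{e_a=-1}\bar z_{y_a}$, with its spatial
exponential removed. We quote three facts from \cite[\S7.5]{C}. First,
if $S$ has $2j+1$ elements,
\[
 \mathcal C(S)=(-\tfrac12)^j\sum\prod_{i=1}^j
       \frac1{(p_i-q_i)(p_{i+1}-q_i)},
\]
summed over the orderings $(p_i)$ of the positive and $(q_i)$ of the
negative sites. Second, if a positive site $p$ and a negative site $q$
are adjoined and both tend to $y\notin S$, then $(p-q)$ times the new
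coefficient tends to $\mathcal C(S)\Upsilon_S(y)$, where
$\Upsilon_S(y)=\sum e_a/(y-y_a)$. Third \cite[Lemma~7.8]{C}, there is
such a set of nonzero integers with $\mathcal C(S)\ne0$,
$\Upsilon_S(0)\ne0$ and
\begin{equation}\label{eq:moments}
 \sum e_ay_a^j=0\qquad(j=1,2,-2,-3,\dots,-6).
\end{equation}

\begin{lemma}\label{lem:word}
There is a signed set $(y_a,e_a)_{a\le J_0}$ of distinct nonzero
integers with $\mathcal C\ne0$ which is the union of three blocks of
charges $1,1,-1$, each satisfying \eqref{eq:moments}.
\end{lemma}
\begin{proof}
Adjoin to the set $S$ above the dilate $t'S$, and the dilate $tS$ with
reversed signs. Each term of $\mathcal C$ contains a given difference
at most once. The product of $\mathcal C$ with the differences of the
paired new sites is therefore holomorphic in these sites near $t'=t$.
Taking the limits one pair at a time, we find the value
$\pm\mathcal C(S)\prod_a\Upsilon_S(ty_a)$ at $t'=t$. It is nonzero for
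small $t\ne0$. Choose rational $t$ and $t'\ne t$ close to it, and clear
denominators.
\end{proof}

Fix an admissible $V$ with coordinates $z^V$ and support $F$. Consider
$K^{o(1)}$ new sites $n_a=KY_a+x_a$, where the $Y_a$ are distinct
nonzero integers, $|Y_a|\le K^{o(1)}$ and $|x_a|\le K^{1/8}$. By
translation covariance the expansion in the new coordinates reads
\[
 \Psi(z)(x)=\sum_{\mm,\mm'}z^{\mm}\bar z^{\mm'}e^{i(\ell\cdot n)x}\,
 \psi_{\mm\mm'}\big((e^{ijx}z_j)_{j\in F}\big),\qquad \ell=\mm-\mm'.
\]
We call $\ell$ the \emph{label}, and write $|\ell|$ for its $\ell^1$
norm. The power series $\psi_{\mm\mm'}$ are measured by the sum of the
moduli of their terms at the radii $2|z_j^V|$, weighted by any fixed
power of the degree. Cauchy's estimate, with equal radii $K^{-o(1)}$ in
the new variables, gives
\begin{equation}\label{eq:cauchy}
 \sum_{|\mm|+|\mm'|=j}\|\psi_{\mm\mm'}\|\lesssim (K^{o(1)})^j .
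\end{equation}
The next lemma adapts the argument of \cite[Proposition~7.9]{C}.

\begin{lemma}\label{lem:taylor}
At each fixed degree, $\|\psi_{\mm\mm'}\|\le K^{1-|\ell|+o(1)}$ if
$\ell\ne0$. If in addition $\mm,\mm'$ have disjoint supports, then
$\|\psi_{\mm\mm'}-\psi_{\mm\mm'}(0)\|\le K^{-|\ell|+o(1)}$.
\end{lemma}
\begin{proof}
We omit factors $K^{o(1)}$. For $|\ell|=1$ the first bound is
\eqref{eq:cauchy}. The second follows from (B2) and Cauchy's estimate,
since $D\Psi-1$ maps $e^{in_ax}$ to a function of $H^2$ norm $O(K)$.

Let $\omega_n^{(j)}$ be the frequencies of the $j$th flow. Then
\begin{equation}\label{eq:hier}
 \sum_n\omega_n^{(j)}(z_n\partial_{z_n}-\bar z_n\partial_{\bar z_n})\Psi
 =(-i\partial_x)^j\Psi+N_j(\Psi).
\end{equation}
The Hamiltonian contains at most $j$ derivatives, so the Taylor
coefficients of $\omega_n^{(j)}$ in the new actions are $O(K^j)$. At
zero new actions the old frequencies are $O(1)$, and the coefficient of
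$z_{n_a}$ in \eqref{eq:hier} gives
$\omega^{(j)}_{n_a}=n_a^j+O(K^{j-1})$.

Let $|\ell|\ge2$. The measure
$\sum\ell_a\delta_{Y_a}-\delta_{\ell\cdot Y}$ does not vanish on
$\Z\setminus\{0\}$. By the Vandermonde determinant, its moment of some
order $2\le j\le|\ell|+2$ is a nonzero integer. For this $j$ the
divisor $\sum\ell_an_a^j-(\ell\cdot n)^j$ has modulus at least $K^j/2$.
Take the coefficient of $z^\mm\bar z^{\mm'}$ in \eqref{eq:hier} and
argue by induction on the degree. The divisor times $\psi_{\mm\mm'}$ is
a sum of terms of three kinds.

Terms of the same degree are $O(K^{j-1})$ times derivatives of
$\psi_{\mm\mm'}$ or $\bar\psi_{\mm'\mm}$. Terms from the Taylor
expansion of the frequencies have lower degree and the same label, so
they are $O(K^{j+1-|\ell|})$. A product of $g$ coefficients of lower
degree with labels $\ell_i$, of which $g_0$ vanish, is bounded by
\[
 K^{j+1-g}\prod_{\ell_i\ne0}K^{1-|\ell_i|}\le K^{j+1-|\ell|-g_0}.
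\]
Divide by the divisor and iterate $|\ell|$ times, starting from
\eqref{eq:cauchy}, to absorb the first kind. This proves the first
bound.

For disjoint supports the second kind is absent. The first kind, and
the products with $g_0>0$, are $O(K^{j-|\ell|})$. In the other
products, replacing a factor by its value at zero costs
$O(K^{j-|\ell|})$ by induction. What remains is the equation for
$\psi_{\mm\mm'}(0)$.
\end{proof}

\subsection{Prescribing the harmonics}

A \emph{key} is a pair
\[
 (\beta,\nu)=(x_1+x_2-x_3,\ x_1^2+x_2^2-x_3^2),\qquad
 x_i\in5\Z,\quad|x_i|\le K^{1/8}.
\]
Put $\Lambda=K^{-4(J_0-1)}$, $\sigma=\Lambda/K$ and
$\lambda=\Lambda\sigma K^{-1/4}$. Note that $\lambda^{-1}\preceq1$. The
\emph{size} of a sum of harmonics $e^{i\beta x-i\nu t}$ is the sum of
the moduli of its coefficients.

\begin{proposition}\label{prop:synth}
Let $V$ be admissible. Let $\mathcal K$ be a set of keys, and take
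$(\beta_j,\nu_j)\in\mathcal K$ and $|g_j|\le\lambda K^{1/8}$ for
$1\le j\le j_*$, where $|\mathcal K|+j_*\le(\log R)^{10}$. For large
$K$ there are bounded real numbers $A_*,B_*$ with the following
property. Choose any $\varepsilon_j\in\OO$ with
$|\varepsilon_j|\le R^{-1}$, and five \emph{terminal} sites $n\in5\Z$,
$|n|\ge R$, with radii in $(0,R^{-1}]$. Then there is an admissible
solution $z^*(t)$, supported on these sites and on a set
$G\subset[-K^2,K^2]$, such that:
\begin{enumerate}
\item $\sup_t\|z_G^*(t)-z^V(t)\|_{H^s}=o(1)$. At the terminal sites
$z_n^*(0)$ is positive and as close as we wish to the given radius.
\item $|A(I_G^*)-A_*|+|B(I_G^*)-B_*|\preceq R^{-1}$.
\item The field $v^*=\Psi(z_G^*)$ equals $g+v_1+v_2+v_3$, where
\[
 g=\sum_jg_je^{i\beta_jx-i(\nu_j+\varepsilon_j)t},\qquad
 \sup_t\|v_3\|_{C^3}\preceq R^{-1},
\]
and $v_1,v_2$ are sums of harmonics with $\beta\in5\Z$ and
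$|\beta|+|\nu|\le K^3$. The sum $v_1$ has size $O(1)$, and its
frequencies satisfy $\operatorname{dist}(\nu,\Z)\ge K^{-8}$. The sum
$v_2$ has size at most $\lambda K^{-1/2}$, and each of its pairs
$(\beta,\nu)$ is at distance at least $3/4$ from $\mathcal K$.
\end{enumerate}
The set $G$ is the union of $F$ and of $K^{o(1)}$ new sites as in
Section~\ref{sec:taylor}, on which $|z_n^*|\le K^{-3+o(1)}$.
\end{proposition}

\begin{proof}
\emph{The sites.}
Let $\iota=(\mathsf k,\mathsf c)$ run over $\mathsf k\in\mathcal K$ and
$\mathsf c\in\Z^{j_*}$ with $|\mathsf c|\le J$ odd. There are
$K^{o(1)}$ such indices. Assign to them distinct primes
$l_\iota\le K^{o(1)}$ larger than $J$ and all $|y_a|$. The
\emph{word} $\ell^\iota$ is the label with entries $e_a$ at the sites
$Kl_\iota y_a+x_i$. Here $y_a$ belongs to the $i$th block of
Lemma~\ref{lem:word}, and $x_1,x_2,x_3$ define $\mathsf k$. Different
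words have disjoint supports. By \eqref{eq:moments} and (B4),
\[
 (\ell^\iota\cdot n,\ \ell^\iota\cdot n^2)=\mathsf k,\qquad
 \ell^\iota\cdot\chi(I^V)=O(K^{-7}K^{5/8})=O(K^{-6}).
\]
In each word single out a positive \emph{control} site. It receives the
initial coordinate $\zeta_\iota\in\C$, where
\begin{equation}\label{eq:polydisc}
 |\zeta_\iota|\le\sigma^{(|\mathsf c|+1)/2}.
\end{equation}
The other sites are \emph{ordinary} and receive positive initial
coordinates. The old initial angles are kept.

\emph{The frequencies.}
Let $X$ be the vector of new actions, including the terminal ones, with
$\|X\|_{\ell^2}\le K^{-5}$. Adjust the old actions so that $\chi_F$ is
unchanged. By the compactness in (B3), the values of $\chi$ at the new
sites are then $\chi(I^V)-X+\epsilon(X)$, where $\epsilon(0)=0$ and
$\epsilon$ has Lipschitz constant $o(1)$ in $\ell^2$.

Give each ordinary site the action $K^{-6}(1+\varsigma_a)$, with
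$0\le\varsigma_a\le1$. As in \cite[\S7.6]{C}, add $\max(t_\iota,0)$ at
one positive ordinary site of each word and $\max(-t_\iota,0)$ at one
negative site. This increases $\ell^\iota\cdot X$ by $t_\iota$. The
system
\begin{equation}\label{eq:rows}
 \ell^\iota\cdot\chi=\mathsf c\cdot\varepsilon
\end{equation}
is therefore a fixed point problem for $t$ with contraction constant
$o(1)$. At its solution all ordinary actions lie in
$[K^{-6},K^{-6+o(1)}]$. The solution is uniformly Lipschitz in
$K^{-6}\varsigma$, in the control and terminal actions, and in the
right side of \eqref{eq:rows}. Until the last step we set $\varepsilon$
and the terminal actions equal to zero.

\emph{The other labels.}
Take $\zeta=0$, and let $|\ell|\le J$ be a label that is not an integer
combination of words. We claim that, for a suitable $\varsigma$, all
such labels satisfy
\begin{equation}\label{eq:nonres}
 K^{-7}\le|\ell\cdot\chi|\lesssim K^{-2}.
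\end{equation}
The upper bound follows from (B4). Restrict $\ell$ and the words to the
ordinary sites, and let $\varsigma'$ be the component of $\ell$
orthogonal to the words.

If $\varsigma'\ne0$, it has at most $JJ_0$ nonzero entries and length
at least $1/J_0$. When $\varsigma$ moves in this direction, $t$ moves
at speed $o(K^{-6})$, so $\ell\cdot\chi$ decreases at speed
$\gtrsim K^{-6}$. The lower bound thus fails on a set of measure
$O(K^{-1})$. There are only $K^{o(1)}$ labels, so one $\varsigma$
serves for all of them.

If $\varsigma'=0$, subtracting words leaves a nonzero label $\ell'$ on
the control sites, with $|\ell'|\le J$. The sum
$\sum\ell'_\iota l_\iota^{-2}$ is nonzero, because the $l_\iota$ are
distinct primes larger than $J$. Its modulus is therefore at least
$K^{-o(1)}$. Since $c_2\ne0$, (B4) gives
$|\ell\cdot\chi|\ge K^{-2-o(1)}$. This proves the claim. All later
changes move $\ell\cdot\chi$ by $o(K^{-7})$.

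\emph{The amplitudes.}
Retain the monomials of $\Psi(z_G)$ of degree at most $J$ in the new
variables and at most $(\log R)^2$ in the old ones. By
\eqref{eq:cauchy} the rest can be put in $v_3$. Call a retained
monomial \emph{resonant} if its label is $\sum j_\iota\ell^\iota$ with
integers $j_\iota$, and its old factor has an integer time frequency.
The old frequencies have a fixed common denominator. Hence, by
\eqref{eq:nonres}, the nonresonant monomials can be put in $v_1$.

In a resonant monomial the old factor has even charge, because $V$ is
admissible. The total charge is one, so $\sum j_\iota$ is odd. Under
\eqref{eq:rows} the monomial has space-time frequency
$\mathsf k+(0,\mathsf c\cdot\varepsilon)$, where $\mathsf k\in\Z^2$ and
$\mathsf c=\sum j_\iota\mathsf c_\iota$ has odd length. Let
$P_{\mathsf k,\mathsf c}(\zeta)$ be the sum of the coefficients of the
resonant monomials with these indices.

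The monomial $\ell^\iota$ of degree $J_0$, without old variables,
contributes $\Lambda_\iota(\zeta)\zeta_\iota$ to $P_\iota$. By
Lemma~\ref{lem:word} and the homogeneity of $\mathcal C$,
\[
 |\Lambda_\iota|=K^{1-J_0+o(1)}K^{-3(J_0-1)}=\Lambda K^{o(1)} .
\]
By Lemma~\ref{lem:taylor}, the other monomials with label
$\pm\ell^\iota$ have total size at most
$K^{-1+o(1)}\Lambda|\zeta_\iota|$. (The label $-\ell^\iota$ has the
wrong charge to occur without old variables.) The monomials with index
$\mathsf c$ and $\sum|j_\iota|\ge3$ have size at most
$K^{o(1)}\sigma^{(|\mathsf c|+3)/2}$, by \eqref{eq:cauchy} and
\eqref{eq:polydisc}. Apart from the terms $\Lambda_\iota\zeta_\iota$,
the resonant monomials with index $\mathsf c$ thus have size at most
\begin{equation}\label{eq:graded}
 K^{-1+o(1)}\Lambda\sigma^{(|\mathsf c|+1)/2}.
\end{equation}

Let $g_\iota=g_j$ when $\mathsf k=(\beta_j,\nu_j)$ and $\mathsf c$ is
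the $j$th unit vector, and $g_\iota=0$ otherwise. By \eqref{eq:graded}
the continuous map
$\zeta_\iota\mapsto\zeta_\iota+(g_\iota-P_\iota)/\Lambda_\iota$
preserves the polydisc \eqref{eq:polydisc}. Brouwer's theorem gives
$\zeta$ with $P_\iota=g_\iota$ for all $\iota$. By \eqref{eq:graded}
again, the terms with $|\mathsf c|>J$ can be put in $v_3$, and those
with $\mathsf k\notin\mathcal K$ in $v_2$. Let $A_*,B_*$ be the values
of $A,B$ at this point.

\emph{The final adjustment.}
Keep $\zeta$ and solve \eqref{eq:rows} with the given $\varepsilon$ and
terminal actions. The old and ordinary actions, and hence their radii
and all coefficients, change by $\preceq R^{-1}$. Finally, the occupied
frequencies are local coordinates on the occupied actions. Move the new
ones into $\OO$ by an arbitrarily small amount, keeping $\chi_F$ and
keeping \eqref{eq:rows} for the words with $\zeta_\iota\ne0$. This is
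possible because the words are disjoint, $J_0$ is odd and
$\mathsf c\cdot\varepsilon\in\OO$. Monomials that involve a vanishing
control are zero.
\end{proof}

\section{A chain of squares}\label{sec:chain}

Let $d$ be an odd integer with $2^d\asymp K^{c_0}$. The constant
$c_0>0$ depends only on $s$. It is so small that each of the finitely
many factors $e^{Cd}$ below, with $C=C(s)$, is at most $K^{1/8}$.

\subsection{The resonance geometry}

Identify $\Z^2$ with $\Z[i]$. A \emph{triangle} $\ft=(p,q;h)$ consists
of unordered nonzero perpendicular legs $p,q$ and the hypotenuse
$h=p+q$. Generation $n$, for $0\le n\le d$, consists of the four points
$i^j(1+i)^n(9+3i)$. The \emph{selected} triangles are:
\begin{itemize}
\item $(p,ip;(1+i)p)$, for $p$ in a generation $n<d$;
\item the four \emph{landing} triangles $\pm(9+3i,1-3i;10)$ and
$\pm(3-9i,27+9i;30)$, whose second legs are called \emph{companions};
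\item the \emph{top} triangle $2^{(d-1)/2}(12-6i,3+6i;15)$, whose legs
lie in generations $d$ and $d-2$.
\end{itemize}
Their vertices are called \emph{marked}, and $h_*$ denotes the top
hypotenuse. Five marked points are axial. All marked points have slope
$0$, $1/3$, $-3$, $2$ or $-1/2$, and lie in the lattice
$p_x+2p_y\equiv0\pmod5$. If $p$ is marked and not axial, then
$25\nmid|p|^2$, so
\begin{equation}\label{eq:five}
 5\nmid p_x .
\end{equation}

Put $H=2^{3d}$. For $p_x\ne0$ define
\[
 \xi(p)=30\,\frac{|p|^2+Hp_y}{p_x},\qquad k_p=Rp+(\xi(p),0).
\]
The function $p_x\xi(p)$ is additive on triangles. For a triangle
without vertical vertex this gives
\begin{align*}
 k_p+k_q-k_h&=(\beta_\ft,0),&\beta_\ft&=\xi(p)+\xi(q)-\xi(h),\\
 |k_p|^2+|k_q|^2-|k_h|^2&=\nu_\ft,&
 \nu_\ft&=\xi(p)^2+\xi(q)^2-\xi(h)^2 .
\end{align*}
Let $\mathcal K$ be the set of pairs $(\beta_\ft,\nu_\ft)$ for which
$\ft$ has at least two marked vertices, no vertical vertex, and all
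three values of $\xi$ in $5\Z$. It consists of $O(d^2)$ keys. For
marked $p$ we have $\xi(p)\in5\Z$, and $k_p$ lies in the group
\[
 \Gamma=\{k\in\Z^2:\ k_x+2k_y\equiv0\ (\mathrm{mod}\ 5),\ k_y\in R\Z\}.
\]

\begin{lemma}\label{lem:geometry}
For large $K$ one can choose $R\in[K^J,2K^J]$ prime to five so that the
following holds for every selected $\ft=(p,q;h)$.
\begin{enumerate}
\item No other triangle with two marked vertices and no vertical vertex
has the pair $(\beta_\ft,\nu_\ft)$.
\item Suppose that $h'$ is marked and that $k,k'\in\Gamma$ satisfy
\begin{equation}\label{eq:decay}
 k+k'=k_{h'}+(\beta_\ft,0),\qquad
 |k|^2+|k'|^2=|k_{h'}|^2+\nu_\ft .
\end{equation}
Then $c|h|\le|h'|\le|h|$ with an absolute $c>0$. If $h'$ is axial, then
$h'=h$ and $\{k,k'\}=\{k_p,k_q\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
After clearing denominators, the identities below are polynomial in $H$
with integer coefficients $O(2^{2d})$. They therefore hold coefficient
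by coefficient.

(1) Let $t,-1/t$ be the slopes of the legs, $t'$ that of the
hypotenuse, and $t''=t-1/t$. Up to powers of $30$, the coefficient of
$H$ in $\beta$ is $t''-t'$, and that of $H^2$ in $\nu$ is
$t''^2+2-t'^2$. The equality $t''=t'$ would force
$|q|/|p|=|p_x/p_y|^3\in\{8^{\pm1},27^{\pm1}\}$. For selected triangles
this ratio is $1$, $2^{\pm1}$ or $3^{\pm1}$. Thus
$(\beta_\ft,\nu_\ft)$ determines $t'$ and $t''$, and hence the
triangle up to a real factor. The constant term of $\beta$ is
$30(q_x^2|p|^2+p_x^2|q|^2)/(p_xq_xh_x)\ne0$, and it determines that
factor.

(2) Drop the index $\ft$ and write $k-k'=(y,Rj)$. Then
\eqref{eq:decay} gives
\[
 y^2=(Rh'_x+\xi(h')-\beta)^2+R^2(h_y'^2-j^2)+2(\nu-\beta^2),
\]
and in particular $|j|\le2|h'|$. At most $K$ polynomials $f(R)$ occur
on the right. If the discriminant of $f$ is nonzero, the graph of
$\sqrt f$ is strictly convex or concave. A strictly convex arc of
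length $l\ge1$ contains $O(l^{2/3})$ lattice points \cite{Ja}. So these
polynomials are squares at only $O(K(K^{J+1})^{2/3})=o(K^J)$ values of
$R$, which we avoid. The discriminant must then vanish:
\begin{equation}\label{eq:disc}
 (j^2-h_y'^2)(\xi(h')-\beta)^2=2(|h'|^2-j^2)(\nu-\beta^2).
\end{equation}
Put $D=\xi(q)-\xi(p)$, a polynomial of degree one in $H$. Additivity
gives
\[
 \beta=\xi(p)+\frac{p_x}{h_x}D,\qquad
 \xi(h)-\beta=\frac{q_x-p_x}{h_x}D,\qquad
 \nu-\beta^2=\frac{2p_xq_x}{h_x^2}D^2 .
\]
Thus $j^2\ne h_y'^2$, and $\xi(h')-\beta$ is a constant multiple of
$D$. Consequently $\xi(h')$ is an affine combination of $\xi(p)$ and
$\xi(q)$ as a polynomial in $H$. This says that $(h',|h'|^2)$ is a
linear combination of $(p,|p|^2)$ and $(q,|q|^2)$. Hence
$|h'|^2=h'\cdot h$. Only five slopes occur, so $c|h|\le|h'|\le|h|$.

If $h'$ is axial, then $h'_x=h_x$, and \eqref{eq:five} gives $h'=h$.
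Now \eqref{eq:disc} reads $j^2=4p_xq_x$, which also fixes $y^2$. The
solutions are $\{k_p,k_q\}$ and its mirror image in the axis. The
latter is not in $\Gamma$, by \eqref{eq:five}.
\end{proof}

\subsection{An orbit of the finite system}

Give each selected triangle a real control $\gamma_\ft(\tau)$. The
finite system for the real amplitudes at the marked points is the sum,
over $\ft=(p,q;h)$, of the contributions
\begin{equation}\label{eq:model}
 a_h'=\gamma_\ft a_pa_q,\qquad a_p'=-\gamma_\ft a_ha_q,\qquad
 a_q'=-\gamma_\ft a_ha_p .
\end{equation}
Put $s_1=(1+s)/2$ and $T_1=8d+1$, and let
$T_2\in[\log^2R,2\log^2R]$. The \emph{windows} are the intervals
$[0,T_1]+T_2\Z$.

\begin{lemma}\label{lem:orbit}
There are $T_2$-periodic controls and amplitudes $a_p(\tau)\ge0$,
$\tau\ge0$, with the following properties. The constants depend only on
$s$.
\begin{enumerate}
\item At $\tau=0$ only the eight legs of the landing triangles are
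nonzero. For $\tau\ge T_1$ the amplitude $a_{h_*}$ is a constant at
least $c|h_*|^{-s_1}$.
\item $a_p\le C|p|^{-s_1}$ and
$|\gamma_\ft|+|\gamma_\ft'|\le C|h|^{s_1}$. At most four controls are
nonzero at any time, and outside the windows only the landing controls
can be nonzero.
\item The limits $a_p(\infty)$ vanish exactly off the axis, and
$|a_p-a_p(\infty)|+|a_p'|\le e^{Cd}e^{-3\tau/4}$.
\item A landing triangle has $\gamma_\ft=\gamma/a_h(\infty)$, where
$0\le\gamma\le1$ and
$\int_{\tau}^{\tau'}\gamma\ge\frac34(\tau'-\tau)-Cd$ for
$\tau\le\tau'$.
\item The system holds up to an error at most $R^{-1}e^{-\tau/4}$. Each
control is within $R^{-1}$ of a partial Fourier sum with
$O(\log^5R)$ terms.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a Gevrey function $0\le\varphi\in C_c^\infty(0,1)$ with integral
one and $|\widehat\varphi(\omega)|\le Ce^{-\sqrt{|\omega|}}$. A
\emph{pulse} is a multiple of a translate of $\varphi$, applied to one
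triangle. It adds the same amount to $a_h^2$ as it removes from $a_p^2$
and from $a_q^2$. While the legs stay positive, a given change of $a_h$
is produced by the pulse of integral $\int da_h/(a_pa_q)$.

Let $\vartheta=2^{-s_1}<1/2$, and start with amplitude one in
generation zero. Use one pulse per unit of time. For $n=0,\dots,d-1$,
move the amount $\vartheta^{n+1}$ into each vertex of generation $n+1$.
Each vertex of generation $n$ is a leg of two of these triangles, so it
keeps $a_p^2=(1-2\vartheta)\vartheta^n$. Next move
$\frac12(1-2\vartheta)\vartheta^d$ into $h_*$. Finally, for
$n=d-1,\dots,0$, empty the four vertices of generation $n+1$ by
negative pulses.

By downward induction, $a_p^2\le\vartheta^n$ in generation $n$ at all
times. Whenever such a vertex is a leg of the active triangle,
$a_p^2\ge\frac12(1-2\vartheta)\vartheta^n$. So the pulse has integral
$O(\vartheta^{-n/2})$, which proves (2) for the pulses.

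At time $T_1$ a vertex $p$ of generation zero has an amplitude
$a_p^\circ\in[c,1]$. Give its companion $q$ this amplitude from the
start. Let $\gamma$ be the convolution of $\varphi$ with the indicator
of $[T_1,T_2-1]+T_2\Z$, and put $\gamma_\ft=\gamma/a_p^\circ$ on the
landing triangle. For $\tau\ge T_1$ set
\[
 a_p=a_q=a_p^\circ\operatorname{sech}\int_0^\tau\gamma,\qquad
 a_h=a_p^\circ\tanh\int_0^\tau\gamma ,
\]
and keep all other amplitudes constant. Repeat the pulses periodically.
They produce an error only for $\tau\ge T_2$, and it is at most
$e^{Cd}e^{-3\tau/4}$. Truncating the Fourier series at frequency
$\log^3R$ gives the last assertion.
\end{proof}

\section{Insertion of the chain into the two-dimensional flow}
\label{sec:insertion}

\begin{proposition}\label{prop:insertion}
There is $\alpha=\alpha(s)>0$ with the following property. Let $V$ be
admissible. Along a sequence $R\to\infty$ there are solutions $W_R$ of
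\eqref{eq:wick}, admissible solutions $V_R$ and axial frequencies $k_R$
such that:
\begin{enumerate}
\item $\|W_R(t)-V_R(t)\|_{H^s}$ decays exponentially as $t\to+\infty$;
\item $\|W_R(0)-V(0)\|_{H^s}
+\sup_{t\ge0}\|W_R(t)-V(t)\|_{H^{s_0}}\to0$;
\item $|k_R|^{s-\alpha}|\widehat W_R(k_R,t)|\ge R^{4\alpha}$ for all
$t\ge R^3$.
\end{enumerate}
\end{proposition}

Take $R$ from Lemma~\ref{lem:geometry} and set
\[
 r=\frac{R^{-s}}{\log R},\quad \mu=\lambda r,\quad \tau=\mu t,\quad
 \varpi=e^{-\tau/4},\quad \rho=R^{-\kappa},\quad L=\rho^{-2},\quad
 N=\frac{RK}\lambda .
\]
The restriction on $s$ enters through the inequalities
\begin{equation}\label{eq:scales}
 rR^{m-1}+R^{-3}/r+R^{-1/4}+L^2/R\le\rho^2 .
\end{equation}
All fields have spectrum in $\Gamma$, a property preserved by the flow.
The axial frequencies with $|k_x|\le L$ are \emph{low}, and all other
frequencies are \emph{high}. The \emph{strip} is the set
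$|k_x|\le2R/K$. No $k_p$ with $p$ marked lies in it.

\subsection{The norm and the transverse propagator}

Let $\|f\|_Z=\|\mathsf w\widehat f\|_{\ell^2}$, where
$\mathsf w(k)=\max(1,|k_x|/N,|k_y|/N)^m$. Let $\|f\|_*$ be the norm of
multiplication by $f$ on $Z$. Since
$\sum_\Gamma\mathsf w^{-2}\preceq R$, we have
$\|f\|_\infty\preceq R^{1/2}\|f\|_Z$. The tame product estimate then
gives
\begin{equation}\label{eq:product}
 \|f\|_*\preceq\|f\|_\infty+R^{1/2}N^{-m}\|f\|_{H^m}
 \preceq R^{1/2}\|f\|_Z .
\end{equation}
The factor $R^{1/2}$ disappears after averaging in time.

\begin{lemma}\label{lem:bilinear}
If $\|f_i\|_Z+\|(i\partial_t+\Delta)f_i\|_Z\le1$, $i=1,2$, on an
interval of length at most one, then the integral of
$\|f_1f_2\|_Z+\|f_1\bar f_2\|_Z$ over it is $\preceq1$.
\end{lemma}
\begin{proof}
By Duhamel's formula it suffices to treat free waves. Suppose that one
factor has a single vertical frequency. Orthogonality in $y$ and
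Zygmund's estimate
$\|e^{it\partial_x^2}f\|_{L^4(\T\times\T)}\lesssim\|f\|_{L^2}$
\cite{Zy} bound the $L^2_{t,x,y}$ norm of the product by the product of
the $L^2$ norms. By Leibniz's rule, one factor in each term of
$(N^{-1}\nabla)^m(f_1f_2)$ carries at most one derivative. Summing over
its vertical frequencies costs $(N/R)^{1/2}\preceq1$.
\end{proof}

For real $A,B$ let $\Omega^{A,B}$ be the Fourier multiplier equal to
$|k|^2$ on the strip and to $|k|^2+A/k_x^2-B/|k|^2$ elsewhere. Let $G$
be as in Proposition~\ref{prop:synth}, and let $z_G$ satisfy
$|z_n|\le\frac32|z_n^V|$ on $F$ and $|z_n|\le K^{-2}$ on the new sites.
By \eqref{eq:cauchy}, the derivatives of $v=\Psi(z_G)$ in $x$ and
$z_G$, up to any fixed order, are $\preceq1$.

\begin{lemma}\label{lem:frame}
There is a real linear operator $\mathcal S(z_G)$ on fields with
$k_y\ne0$, with $\|\mathcal S-1\|+\|D\mathcal S\|\preceq R^{-1}$ on
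$Z$, such that the following holds. If $z_G$ follows the axial flow,
the substitution $w=\mathcal Sb$ transforms
\begin{equation}\label{eq:linear}
 i\dot w=(-\Delta+2|v|^2-2M(v))w+v^2\bar w
\end{equation}
into $i\dot b=(\Omega^{A(I_G),B(I_G)}+\mathcal H+\mathcal R)b$. Here
$\|\mathcal R\|\preceq R^{-3}$ and $\|\mathcal H\|\preceq1$. The matrix
$\mathcal H$ is Hermitian, preserves $k_y$ and is supported on the
strip. Moreover
$|\omega_n(I_G)-\Omega_{(n,0)}^{A(I_G),B(I_G)}|\preceq R^{-3}$ for
$|n|>2R/K$.
\end{lemma}
\begin{proof}
Fix $k_y$. The equation for $(w,\bar w)$ has generator
$\mathsf D+\mathsf V$, where
\[
 \mathsf D=\begin{pmatrix}|k|^2&0\\0&-|k|^2\end{pmatrix},\qquad
 \mathsf V=\begin{pmatrix}\mathcal V&v^2\\-\bar v^2&-\mathcal V\end{pmatrix},
 \qquad \mathcal V=2|v|^2-2M(v).
\]
Write $O_j$ for a matrix whose entries $(n,n')$ are
$\preceq R^{-j}(1+|n-n'|)^{-C_1}$, together with $C_1$ derivatives in
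$z_G$. Here $C_1$ is a large absolute number which may decrease at each
step. Call a nondiagonal entry \emph{removable} if $|n-n'|\le R/(2K)$
and either $\max(|n|,|n'|)>R/K$, or $k_y\ne0$ and the entry joins the
two copies. The corresponding eigenvalues of $\mathsf D$ differ by at
least $R/K$.

Choose $X=O_1$ so that $[\mathsf D,X]$ cancels the removable part of
$\mathsf V$. After the substitution $e^X$ the removable part is $O_1$.
Two more steps, with exponents $O_2$ and $O_3$, reduce it to $O_3$. The
substitutions are real and symplectic. For $k_y\ne0$, what remains up
to $O_3$ is a Hermitian matrix on the strip and a real diagonal.

We compute the diagonal for $|n|>2R/K$. Near this row, the blocks of
$X$ within one copy are $n^{-1}$ times a convolution, up to $O_2$. The
blocks between the copies are $O_2$. Convolutions commute, so the
diagonal entries of $[[\mathsf V,X],X]$ and $[\dot X,X]$ are $O_3$. The
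matrices $\mathsf V$ and $\dot X$ have zero diagonal, and the later
steps change the diagonal by $O_3$. There remains the diagonal of
$\frac12[\mathsf V,X]$, which up to $O_3$ equals
\[
 \sum_{l\ne0}\frac{|\widehat{\mathcal V}(l)|^2}{n^2-(n+l)^2}
 -\sum_l\frac{|\widehat{v^2}(l)|^2}{2|k|^2}
 =\frac{\int|v|^4-M^2}{n^2}-\frac{\int|v|^4}{2|k|^2}+O_3 ,
\]
the sums being over $|l|\le R/(2K)$. By \eqref{eq:liouville}, the
further substitution $\exp(-i(2n^{-2}-|k|^{-2})\mathcal G)$ outside the
strip gives the stated form.

Now take $k_y=0$ and $k=(n,0)$ outside the strip, and write $\Omega$
for the multiplier in the statement. The same construction gives a
function $h$ which solves \eqref{eq:linear} with an $L^2$ error
$\preceq R^{-3}$ and satisfies
$\|h-e^{inx-i\Omega_kt}\|_{L^2}\preceq R^{-1}$. The site $n$ is empty,
so $y=(D\Phi(v)h)_n$ satisfies
$|i\dot y-\omega_ny|\preceq R^{-3}$. By \eqref{eq:smooth},
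$|e^{i\Omega_kt}y-1|\preceq R^{-1}$. The time average of $i\dot y/y$ is
therefore $\Omega_k$, which proves the last claim.
\end{proof}

\subsection{The axial equations and the error}

Choose $T_2$ so that $2\pi\mu/T_2$ is rational with odd denominator.
Apply Proposition~\ref{prop:synth} to the set $\mathcal K$ of
Section~\ref{sec:chain} and to the Fourier truncation of
\begin{equation}\label{eq:g}
 g=-\frac{i\lambda}2\sum_{\ft\text{ selected}}\gamma_\ft(\mu t)\,
    e^{i\beta_\ft x-i(\nu_\ft+\varepsilon_\ft)t}.
\end{equation}
The truncation error goes into $v_3$. The numbers $A_*,B_*$ do not
depend on the $\varepsilon_\ft$. So, with $\Omega=\Omega^{A_*,B_*}$, we
may choose $\varepsilon_\ft\in\OO$ such that
\begin{equation}\label{eq:match}
 \Omega_{k_p}+\Omega_{k_q}-\Omega_{k_h}=\nu_\ft+\varepsilon_\ft
\end{equation}
up to an error $R^{-3}$. The terminal sites are the five axial $k_h$,
with radii $ra_h(\infty)$ attained up to a relative error $R^{-1}$. Put
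$V_R=\Psi(z^*)$.

At the terminal sites replace $\Omega_k$ by the exact frequency of
$z^*$. Then alter it at the four companions so that \eqref{eq:match} is
exact on the landing triangles. By Lemma~\ref{lem:frame} and (B3),
these changes and the remaining errors in \eqref{eq:match} are
$\preceq R^{-3}+r^2\preceq\rho^2r$. The reference field is
\[
 b_0=(z^*-z_G^*)+r\sum_{p\text{ marked}}
       (a_p(\tau)-a_p(\infty))\,e^{ik_p\cdot(x,y)-i\Omega_{k_p}t}.
\]

Let $u$ be an $H^m$ solution and $P_0$ the average in $y$. Put
$U=P_0u$, $w=u-U$, $z=\Phi(U)$ and $v=\Psi(z_G)$. The exact equations
are
\begin{align}
 \dot z&=-i\omega(I)z+D\Phi(U)(-if),\label{eq:z}\\
 f&=2U(P_0|w|^2-M(w))+\bar UP_0(w^2)+P_0(|w|^2w),\notag\\
 i\dot w&=(-\Delta+2|U|^2-2M(u))w+U^2\bar w
   +(1-P_0)(2U|w|^2+\bar Uw^2+|w|^2w).\label{eq:w}
\end{align}
Let $b_{\rm ax}$ be the high part of $z$, and put
\[
 b_\perp=\mathcal S(z_G)^{-1}w,\qquad b=b_{\rm ax}+b_\perp,\qquad
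 e=b-b_0 .
\]
Fix a terminal slow time $S$. For $|n|\le L$ define $\theta_n$ and
$\delta_n$ by
\[
 \theta_n(t)=\int_t^{S/\mu}(\omega_n(I)-\omega_n(I^*))\,dt',\qquad
 z_n=e^{i\theta_n}(z_n^*+\delta_n).
\]
We assume that $\delta=0$ at $\tau=S$ and that, on an interval
$0\le\tau_1\le\tau\le S$,
\begin{equation}\label{eq:boot}
 \|e\|_Z+\|\delta\|_{\ell^2}\le\rho r\varpi .
\end{equation}
Then $U$ stays in the ball where \eqref{eq:smooth} holds. Call a term
\emph{negligible} if the integral of its norm over every subinterval of
physical length at most one is $\preceq\rho^2r^2\varpi$. Let
$\mathcal Q(b)$ be the high part of
\[
 2v^*(|b|^2-|b_{\rm ax}|^2)+\bar v^*(b^2-b_{\rm ax}^2).
\]

\begin{lemma}\label{lem:error}
Under \eqref{eq:boot} one has
$\|\delta\|_{\ell^2}\preceq\rho^2r\varpi$ and
$\|\theta\|_{\ell^\infty}\preceq\rho^2\varpi$. Up to negligible terms
in $Z$,
\begin{equation}\label{eq:e}
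 i\dot e=(\Omega+\mathcal H)e+\mathcal Be+\mathcal F,\qquad
 \mathcal B=D\mathcal Q(b_0),\quad
 \mathcal F=\mathcal Q(b_0)-(i\partial_t-\Omega)b_0 .
\end{equation}
Here $\mathcal H$ is extended to the axial part of the strip by the
real diagonal $\chi_n(I)$.
\end{lemma}
\begin{proof}
\emph{Rough bounds.}
Write $U=v+b_{\rm ax}+\psi$ and $z'=z-z_G$. Then $\psi$ is the low part
of $z'$ plus $\int_0^1(D\Psi(z_G+yz')-1)z'\,dy$. Use \eqref{eq:smooth}
with $j=-1,-1/4,m-1$, the embedding $H^{3/4}(\T)\subset L^\infty$, and
\eqref{eq:product}. This gives
\begin{equation}\label{eq:psi}
 \|\psi\|_Z\preceq\|\delta\|+\rho^2r,\qquad
 \|\psi\|_*\preceq L^{1/2}\|\delta\|+\rho r .
\end{equation}
Also $\|I-I^*\|_{\ell^1}\preceq\|\delta\|+r^2\varpi$ and
$|M(u)-M(v)|\preceq r^2$.

Every term of $f$, and of the difference between \eqref{eq:w} and
\eqref{eq:linear}, contains a factor $w$, and
$\|w\|_Z\preceq r\varpi$. By \eqref{eq:product}, the terms quadratic in
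$(U-v,w)$ are $\preceq R^{1/2}r^2\varpi$. The cubic ones are
$\preceq Rr^3\varpi$, hence negligible. The velocity of $z_G$ differs
from that of its own axial flow by $\preceq R^{1/2}r^2$, which has a
negligible effect on $\dot{\mathcal S}b_\perp$. Since
$\mathcal Hb_0=0$, we obtain
$\|(i\partial_t+\Delta)e\|_Z\preceq\rho r\varpi$. By
Lemma~\ref{lem:bilinear}, all products of two components of $e$ are
negligible.

\emph{Low modes.}
From \eqref{eq:z},
\[
 e^{i\omega(I^*)t}\delta(t)=-\int_t^{S/\mu}\mathcal Tf\,dt',\qquad
 \mathcal Tf=e^{i\omega(I^*)t'-i\theta}P_{\le L}D\Phi(U)(-if).
\]
As an operator into $\ell^2$, $\mathcal T$ has norm $O(1)$ on $L^2$ and
$O(L)$ on $H^{-1}$. Moreover $\|\dot U\|_{L^2}\preceq1+rR^2$, so
$\|\dot{\mathcal T}\|\preceq L^2+rR^2$ on $L^2$.

Up to negligible terms we may replace $w$ by $b_\perp$ in $f$, and
assume that one factor comes from $b_0$. We are left with the terms
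$Uh$, $U\bar h$ and $\bar Uh'$, where
\[
 h=\sum_{l\ne0}\overline{b_{0,k}}\,y_{k+(l,0)}e^{ilx},\qquad
 h'=\sum_lb_{0,k}\,y_{(l,0)-k}e^{ilx} .
\]
Here $k=k_p$ with $p$ marked and not axial, and $y$ is $b_0$ or $e$.
The term $l=0$ of $h$ is cancelled by $M(w)$.

Multiplication by $U$ is bounded on $H^{-1}$, so the part $|l|>R$
contributes $\preceq(L/R)r^2\varpi$ to $\mathcal Tf$. For $|l|\le R$
the free time frequencies are $l(2k_x+l)$ and $|k|^2+|(l,0)-k|^2$. Both
have modulus $\gtrsim R(1+|l|)$. Since
$\|(i\partial_t+\Delta)y\|_{L^2}\preceq r$, this part of $h$ or $h'$
equals $\partial_th_1+h_2$ with
$\|h_1\|_\infty+\|h_2\|_{L^2}\preceq r^2\varpi/R$. Integration by parts
and \eqref{eq:scales} give
\[
 \|\delta\|\preceq\mu^{-1}r^2(\rho^2+L^2/R+rR)\varpi
 \preceq\rho^2r\varpi .
\]
Hence $\|I-I^*\|_{\ell^1}\preceq\rho^2r\varpi$, and (B3) gives the
bound on $\theta$.

\emph{High modes.}
Now $\|v-v^*\|_*\preceq\rho^2$, and \eqref{eq:psi} gives
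$\|\psi\|_Z\preceq\rho^2r$ and $\|\psi\|_*\preceq\rho r$. Pair the
first bound on $\psi$ with $b_0$ and the second with $e$. It follows
that, in the quadratic terms, we may drop $\psi$ and replace $v$ by
$v^*$ and $\mathcal S$ by $1$. In \eqref{eq:z} we may replace $D\Phi$
by $1$, because the high part of $D\Phi-1$ has norm $O(L^{-1})$ on $Z$.
The high part of $v^*M(w)$ is negligible because $v^*$ is smooth.

Finally, $\mathcal R$ and the differences between the actual diagonal
and $\Omega$ outside the strip are $\preceq\rho^2r$. They act on
components of size $\preceq r\varpi$, except at the terminal sites.
There the difference is $\omega(I)-\omega(I^*)$, which is itself
$\preceq\rho^2r\varpi$.
\end{proof}

\subsection{Resonant forcing and the linear terms}

Let $\mathcal P$ be the set of the eight frequencies $k_p,k_q$ of the
legs of the landing triangles. On $\C^{\mathcal P}$ define the real
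linear involution $\mathcal A$ by
$(\mathcal A\eta)_{k_p}=-\bar\eta_{k_q}$ and
$(\mathcal A\eta)_{k_q}=-\bar\eta_{k_p}$. Fix $\tau_0=C(s)\log K$ so
large that $\sum_p|a_p-a_p(\infty)|\le\lambda/K$ for $\tau\ge\tau_0$.

\begin{lemma}\label{lem:normal}
There are a real linear operator $\mathcal N(t)$ and a field
$\mathfrak p(t)$, independent of $u$ and $S$, with
$\|\mathcal N\|\preceq r$ and $\|\mathfrak p\|_Z\preceq r^2\varpi$,
such that the following holds. Put
$\tilde e=e+\mathcal Ne+\mathfrak p$, and let $\eta$ be the restriction
of $e^{i\Omega t}\tilde e$ to $\mathcal P$. Under \eqref{eq:boot},
\begin{equation}\label{eq:early}
 \Big|\frac d{d\tau}\|\tilde e\|_Z\Big|\le C\|\tilde e\|_Z+E .
\end{equation}
For $\tau\ge\tau_0$ one has moreover
\begin{align}
 \Big|\frac d{d\tau}\|\tilde e\|_Z\Big|
 &\le(C\mathbf 1_{\rm windows}+o(1))\|\tilde e\|_Z+C|\eta|+E,
 \label{eq:late}\\
 |\eta'-\gamma\mathcal A\eta|&\lesssim K^{-1/2}\|\tilde e\|_Z+E .
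 \label{eq:block}
\end{align}
Here $C=C(s)$, and $\mu E$ is a negligible function.
\end{lemma}
\begin{proof}
The contribution of $v_3$ to \eqref{eq:e} is negligible. The field
$\mathcal F$ and the matrix $\mathcal B$ are then sums of oscillating
terms, whose amplitudes depend only on $\tau$. The \emph{divisor} of a
term is the difference between its time frequency, with each input
oscillating according to $\Omega$, and the value of $\Omega$ at its
output. Up to an error $\preceq R^{-1}$ it can be computed with $|k|^2$
in place of $\Omega_k$ and with $\varepsilon_\ft=0$.

\emph{The forcing.}
A term of $\mathcal Q(b_0)$ comes from two marked points $p,p'$ and a
harmonic $(\beta,\nu)$. Its output is $Rp''+(x,0)$, where
$p''=p\pm p'$, $x\in5\Z$ and $|x|\le2K^3$. The output is high, so
$p''\ne0$. If the three points do not form a triangle, the divisor is
$\gtrsim R^2$. If they do, it is $\gtrsim R$ unless
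\[
 p''_x\,x=30(|p''|^2+Hp''_y).
\]
This equality forces $p_x''\ne0$ and $x=\xi(p'')$. The output then lies
outside the strip, the triangle has a key
$(\beta,\nu')\in\mathcal K$, and the divisor is $\pm(\nu'-\nu)$. Its
modulus is at least $K^{-8}$ for the harmonics of $v_1$ and $v_2$. For
those of $g$ it is at least one, unless the triangle is selected and
the harmonic is its own. This is Lemma~\ref{lem:geometry}(1).

By \eqref{eq:g} and \eqref{eq:match}, the exceptional terms reproduce
\eqref{eq:model}. For instance, the amplitude at $k_h$ is
$i\lambda r^2\gamma_\ft a_pa_q$, while that of
$(i\partial_t-\Omega)b_0$ is $i\lambda r^2a_h'$. The error in
\eqref{eq:match} produces a phase $\preceq\rho^2\tau$. By
Lemma~\ref{lem:orbit}(3) and (5), these terms cancel
$(i\partial_t-\Omega)b_0$ up to a negligible error. Define
$\mathfrak p$ by dividing all other terms by their divisors, with the
sign that cancels them. Its part in the strip is
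$\preceq r^2\varpi/R$.

\emph{The linear terms.}
Apart from the restriction to high modes and the omission of purely
axial interactions,
\[
 \mathcal Be=2(v^*\bar b_0+\bar v^*b_0)e+2v^*b_0\bar e .
\]
Each harmonic and marked point contributes a partial shift or
reflection of the Fourier lattice, bounded on $Z$. Since
$\sum a_p\le C$, the part coming from $v_2$ has norm
$O(\mu K^{-1/2})$. Consider $g+v_1$.

An entry of the second term joins $k$ and $k'$, where
$k+k'=k_h+(\beta,0)$ and $h$ is marked. For $k=(n,Rj)$ its divisor is,
up to sign,
\[
 2(n-\beta)\big(n-(k_h)_x\big)+2R^2j(j-h_y)+\beta^2-\nu .
\]
We claim that this is $\gtrsim R$ in modulus if $k$ is in the strip. If
$j(j-h_y)\ne0$, the second term dominates. If $j=0$, then
$|n|>L>|\beta|$ and the first term dominates. If $j=h_y\ne0$, the first
term dominates unless $n=\beta$. In that case $k'=((k_h)_x,0)$, which
is not in $\Gamma$ by \eqref{eq:five}. This proves the claim, and the
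same holds for $k'$.

Outside the strip the divisor is at least $K^{-8}$, except for the
entries of $g$ that satisfy \eqref{eq:decay}. These form an operator
$\mathcal B_{\rm res}$. By Lemma~\ref{lem:geometry}(2), each active
control meets boundedly many marked points, all of comparable length.
Lemma~\ref{lem:orbit}(2) therefore gives
\begin{equation}\label{eq:bres}
 \|\mathcal B_{\rm res}\|\le C(s)\mu .
\end{equation}

The first term of $\mathcal B$ is Hermitian. Consider its entries that
come from an axial marked point $h$ and have an endpoint
$k_p\in\mathcal P$. Their divisors have leading part $\pm2R^2h_xp_x$ or
$\pm2R^2h_x(p_x-h_x)$, which is nonzero by \eqref{eq:five}. Let
$\mathcal B_H$ be the Hermitian matrix left after removing these
entries.

Define $\mathcal N$ by dividing these entries, and the nonresonant
entries of the second term, by their divisors. Then
$\|\mathcal N\|\preceq r$, and the entries of $\mathcal N$ that touch
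the strip have norm $\preceq r/R$. In the equation for $\tilde e$, the
products of $\mathcal N$ or $\mathfrak p$ with $\mathcal H$ thus
contribute $\preceq r^2\varpi/R$. Their products with $\mathcal B$ or
$\mathcal F$, and the derivatives of their amplitudes, contribute
$\preceq r^3\varpi$. Up to negligible terms,
\[
 i\partial_t\tilde e
 =(\Omega+\mathcal H+\mathcal B_H+\mathcal B_{\rm res})\tilde e
   +O(\mu K^{-1/2})\tilde e .
\]

\emph{The inequalities.}
The weight $\mathsf w$ commutes with $\Omega+\mathcal H$. The shifts in
$\mathcal B_H$ have length at most $RK^{1/2}$, so
$\|[\mathsf w,\mathcal B_H]\mathsf w^{-1}\|\lesssim rRK^{1/2}/N
=\mu K^{-1/2}$. With \eqref{eq:bres} this proves \eqref{eq:early}.

For $\tau\ge\tau_0$, all entries that come from off-axis marked points
have total norm $O(\mu/K)$. By Lemma~\ref{lem:geometry}(2), the other
entries of $\mathcal B_{\rm res}$ join the legs of the top triangle or
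of a landing triangle. The former vanish outside the windows, and the
latter involve only $\eta$. This gives \eqref{eq:late}. In the rows
$\mathcal P$, the matrix $\mathcal H$ vanishes and $\mathcal B_H$
contains only off-axis points. Since \eqref{eq:match} is exact on the
landing triangles, Lemma~\ref{lem:orbit}(4) gives \eqref{eq:block}.
\end{proof}

\subsection{Passage to the half-line}

Let $P_\pm=(1\pm\mathcal A)/2$. For $S\ge\tau_0$ and small $\eta_0$ in
the range of $P_-$, prescribe $u$ at $\tau=S$ as follows: $\delta=0$,
$\tilde e$ is supported on $\mathcal P$, and $\eta=\eta_0$. This
determines an $H^m$ datum, because $1+\mathcal N$ is invertible. Solve
\eqref{eq:wick} backwards.

Suppose that \eqref{eq:boot} holds on $[\tau_0,S]$ and that
$P_-\eta(\tau_0)=0$. Let $X$ and $Y$ be the suprema of
$\|\tilde e\|_Z/\varpi$ and $|\eta|/\varpi$ on this interval. In
\eqref{eq:block} integrate $P_-\eta$ forwards from $\tau_0$ and
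$P_+\eta$ backwards from $S$. By Lemma~\ref{lem:orbit}(4),
\[
 Y\lesssim e^{Cd}(K^{-1/2}X+E_0),\qquad\text{where }E_0\preceq\rho^2r .
\]
The windows have length $T_1=O(d)$ and density $o(1)$. So the first
coefficient in \eqref{eq:late} has integral at most
$Cd+(\tau'-\tau)/8$ over $[\tau,\tau']$. Since
$\|\tilde e\|_Z=|\eta|$ at $\tau=S$, Gronwall's inequality gives
\[
 X\lesssim e^{Cd}(Y+E_0).
\]
As $e^{Cd}\le K^{1/8}$, we conclude that $X\preceq\rho^2r$. Together
with Lemma~\ref{lem:error},
\begin{equation}\label{eq:improved}
 \|e\|_Z+\|\delta\|_{\ell^2}\preceq\rho^2r\varpi .
\end{equation}
For $J$ large this strictly improves \eqref{eq:boot}.

Let $\mathcal O$ be the set of pairs $(S,\eta_0)$, $S\ge\tau_0$, for
which \eqref{eq:boot} holds strictly on $[\tau_0,S]$. It is relatively
open and has uniformly bounded sections. The continuous map
$(S,\eta_0)\mapsto P_-\eta(\tau_0)$ has no zero on its relative
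boundary, by \eqref{eq:improved}. At $S=\tau_0$ this map is the
identity and the section contains zero. By the homotopy invariance of
the Brouwer degree, it has a zero in the section over every $S$.

For such a solution, \eqref{eq:early} loses only the factor
$e^{C\tau_0}\preceq1$ on $[0,\tau_0]$. By continuity, \eqref{eq:boot}
and \eqref{eq:improved} extend to $[0,S]$.

\begin{proof}[Proof of Proposition~\ref{prop:insertion}]
Let $u_S$ be the solution just found. By \eqref{eq:smooth}, $\Psi$ is
Lipschitz in $H^s$ and in $H^{s_0}$ on our $H^{m-1}$ ball. Also
$\|f\|_{H^j}\lesssim N^j\|f\|_Z$ for $0\le j\le m$.
Lemma~\ref{lem:error}, \eqref{eq:improved} and
Proposition~\ref{prop:synth}(1) give, uniformly for $0\le\tau\le S$ and
in $S$,
\[
 \|u_S-V_R\|_{H^s}\preceq\varpi,\qquad \|u_S-V\|_{H^{s_0}}=o(1).
\]
The second bound uses $N^{s_0}r\preceq\rho$. By
Lemma~\ref{lem:orbit}(1),
$\|b_0(0)\|_{H^s}\lesssim rR^s+o(1)=o(1)$. Since
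$\|e\|_{H^s}\preceq\rho^2$, we also have
$\|u_S(0)-V(0)\|_{H^s}=o(1)$.

Put $k_R=k_{h_*}$. By (B2), $|k_R|^s|\widehat u_S(k_R)-z_{k_R}|=O(1)$.
For $T_1\le\tau\le S$, Lemma~\ref{lem:orbit}(1) then gives
\[
 |k_R|^s|\widehat u_S(k_R)|\gtrsim\frac{|h_*|^{s-s_1}}{\log R}
 \gtrsim\frac{R^{7\alpha}}{\log R},\qquad
 \alpha=\frac{c_0(s-1)}{28J}.
\]
Here $|k_R|\le R^2$ and $T_1/\mu\le R^3$.

The data $u_S(0)$ are bounded in $H^m$. Let $S\to\infty$ along a
sequence on which they converge in $H^{s_0}$, and let $W_R$ be the
solution with the limiting datum. The preceding estimates pass to $W_R$
by continuous dependence in $H^{s_0}$ and weak lower semicontinuity in
$H^s$. They give (1)--(3).
\end{proof}

\section{Iteration along one trajectory}\label{sec:limit}

Successive insertions are joined by the following result of Chen
\cite[Proposition~4.2]{C}, which we state for \eqref{eq:wick}. The
constant potentials in his statement are here minus twice the masses.

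\begin{proposition}[Chen]\label{prop:history}
Let $1<s_0<s$. Let $V$ be a smooth axial solution that is periodic in
time, and let $Y$ be a solution such that $\|Y(t)-V(t)\|_{H^s}$ decays
exponentially as $t\to+\infty$. Let $W_n$ be solutions with
\[
 \|W_n(0)-V(0)\|_{H^s}+\sup_{t\ge0}\|W_n(t)-V(t)\|_{H^{s_0}}\to0 .
\]
Then for large $n$ there are solutions $Y_n$ such that
$\|Y_n(t)-W_n(t)\|_{H^s}$ decays exponentially and
$\sup_{t\ge0}\|(Y_n-W_n)-(Y-V)\|_{H^s}\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
A small constant $a\ne0$ has Birkhoff support $\{0\}$ and
$\chi_0=-|a|^2$. It generates an admissible solution whenever
$|a|^2\in\OO$, and such constants are dense near zero. Let $Y_0=V_0$ be
one of these solutions, and fix $\epsilon_0>0$.

Suppose that $Y_{j-1}$ converges exponentially in $H^s$ to an
admissible $V_{j-1}$. Apply Proposition~\ref{prop:insertion} to
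$V_{j-1}$, and then Proposition~\ref{prop:history}. We obtain solutions
$Y^R$ converging exponentially to the admissible solutions $V_R$. As
$R\to\infty$,
\[
 \|Y^R(0)-Y_{j-1}(0)\|_{H^s}
 +\sup_{t\ge0}\|Y^R(t)-Y_{j-1}(t)\|_{H^{s_0}}\to0 ,
\]
and $Y^R-W_R$ stays bounded in $H^s$, uniformly for $t\ge0$. Choose
$R=R_j\ge j$ and put $Y_j=Y^R$, $V_j=V_R$, $k_j=k_R$. We take $R_j$ so
large that:
\begin{itemize}
\item $\|Y_j(0)-Y_{j-1}(0)\|_{H^s}\le2^{-j}\epsilon_0$;
\item $|k_j|^{s-\alpha}|\widehat Y_j(k_j,t)|\ge\frac34R_j^{4\alpha}$
for $t\ge R_j^3$;
\item $|k_i|^{s-\alpha}|\widehat Y_j(k_i,t)-\widehat Y_{j-1}(k_i,t)|
\le2^{-j-2}$ for $i<j$ and $t\ge0$.
\end{itemize}
The data converge in $H^s$ to some $u_0$ within $\epsilon_0$ of $a$. By
continuous dependence, $Y_j(t)$ converges at each time to the solution
with datum $u_0$. The last two conditions give the stated bound, and
removing the gauge does not change Fourier moduli.
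\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The solution of Theorem~\ref{thm:modes} satisfies
$\|u(t)\|_{H^{s-\alpha}}\ge\frac12R_j^{4\alpha}$ for all $t\ge R_j^3$.
So the norm tends to infinity, and at $t=R_j^3$ it is at least
$\frac12t^{4\alpha/3}$. This proves the theorem near zero and near
small constants. Both conclusions are preserved, with the same
$\alpha$, by the symmetries $u\mapsto lu(l^2t,lx,ly)$ for positive
integers $l$, and by Galilean transformations. Every plane wave is the
image of a small constant under these symmetries.
\end{proof}

\end{document}
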